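# Zeros and global splitting of holomorphic Poisson structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Poisson structure on a Fano manifold vanishes along a curve. This is the zero-locus case of Bondal's conjecture in all dimensions, and it completes the proof of that conjecture in dimensions six and seven. The same conclusion holds on any projective Poisson variety, however singular, with an ample Poisson module or an ample prequantum line bundle. We also prove the conjecture of Druel, Pereira, Pym and Touzet on zeros of Poisson structures on compact Kähler manifolds, and their global Weinstein splitting conjecture for projective manifolds. Along the way we obtain the Beauville–Bogomolov decomposition for regular foliations with $c_1=0$ on projective manifolds.

## 1. Introduction

We work over $\mathbb C$. Varieties are irreducible and manifolds are connected.

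Huebschmann [Hu, §4] showed that prequantization makes sense for any Poisson algebra, singular or not. On a Poisson variety $(X,\pi)$ his notion takes the following form. A *Poisson connection of curvature $c\pi$* on a line bundle $L$, where $c\in\mathbb C$, is a bilinear map $\{\,,\}:\mathcal O_X\times L\to L$ that is a derivation in the first variable and satisfies
$$\{f,gs\}=\{f,g\}s+g\{f,s\},\qquad \{f,\{g,s\}\}-\{g,\{f,s\}\}-\{\{f,g\},s\}=c\{f,g\}s .$$
For $c\neq0$ this is a prequantum line bundle, and for $c=0$ it is a Poisson module. Lie derivatives along Hamiltonian vector fields make the anticanonical bundle of any Poisson manifold a Poisson module.

This paper studies how the global geometry of $X$ and $L$ forces the bracket to degenerate. Let $D_{2k}(\pi)$ be the locus where $\pi$ has rank at most $2k$.

### Three conjectures and what was known

**Bondal's conjecture** [Bon]. *If $X$ is a Fano manifold and $0\le 2k<\dim X$, then $\dim D_{2k}(\pi)\ge 2k+1$.*

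Polishchuk [Po] and Beauville [Be] proved the bound for $D_{2r-2}$, where $2r$ is the generic rank. Gualtieri and Pym [GP] proved it for $D_{2n-4}$ when $\dim X=2n$. Druel, Pereira, Pym and Touzet [DPPT3] recently proved it for $D_{2n-4}$ when $\dim X=2n+1$. Thus the conjecture was known for $\dim X\le5$; see [Az] for further evidence. In high dimension it was not known whether $\pi$ has any zero.

The other two conjectures are from [DPPT2, §1.4]. In both, $X$ is a compact Kähler manifold and $2r$ is the *minimal* rank of $\pi$.

**Vanishing conjecture.** *One has $h^{2j,0}(X)\ne0$ for all $j\le r$. In particular, $\pi$ has a zero if $h^{2,0}(X)=0$.*

This was known for projective $X$ of dimension at most $6$, for Fano $X$ of dimension $7$, and for Fano $X$ of dimension $8$ with $b_2=1$ [DPPT2].

**Splitting conjecture.** *Some covering space of $X$ is the Poisson product of a symplectic manifold of dimension $2r$ and a Poisson manifold.*

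This was known when there is a simply connected compact leaf [DPPT1], when the corank is at most one, and for projective $X$ with $r=1$ or $\dim X\le5$ (see [DPPT2]).

### Results

**Theorem A.** *Let $(X,\pi)$ be a projective Poisson variety of positive dimension, with arbitrary singularities. Suppose that some ample line bundle has a Poisson connection of curvature $c\pi$. Then $\dim D_0(\pi)\ge1$. In particular, every Poisson structure on a Fano manifold vanishes along a curve.*

Together with the results quoted above, this gives:

**Corollary.** *Bondal's conjecture holds in dimension at most seven. It holds in all dimensions for Poisson structures of rank at most four.*

**Theorem B.** *The vanishing conjecture holds for all compact Kähler manifolds.*

**Theorem C.** *The splitting conjecture holds for all projective manifolds. More precisely, the universal cover is a Poisson product $(M\times\mathbb C^{a})\times Z$. Here $M\times\mathbb C^a$ is symplectic, $M$ is projective and simply connected, and the Poisson structure of $Z$ has a zero.*

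A *regular foliation* is an involutive subbundle of the tangent bundle. Our methods also give a structure theorem for those with $c_1=0$.

**Theorem D.** *Let $F$ be a regular foliation on a compact Kähler manifold $X$, with $c_1(F)=0$ in $H^2(X,\mathbb R)$.*

1. *There is a regular foliation $G$ with $T_X=F\oplus G$, and $\det F$ is torsion.*
2. *If $X$ is projective, it has a finite étale cover $M\times Y$ on which $F=T_M\boxplus\mathcal H$. Here $M$ is simply connected with $c_1(M)=0$, and $\mathcal H$ is a regular foliation on $Y$ that is Hermitian flat as a vector bundle.*

Earlier cases include codimension one [To], foliations with a compact leaf [LPT], numerically flat $F$ [PT, DPPT2], and rank two on projective manifolds [DPPT2]. Part (1) was also known when $K_X$ is pseudoeffective [LPT].

We do not prove Bondal's bound for the intermediate loci in dimension eight and higher. Nor do we prove Theorems C and D(2) for non-projective manifolds.

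### Methods

There are three new ingredients:

- an isoperimetric obstruction for leaves with trivial canonical bundle (§2);
- a flatness theorem for transcendental foliations (§4);
- a valuation argument at isolated zeros (§6.3).

We use the Monge–Ampère equation in the way Demailly, Peternell and Schneider used it to study fundamental groups [DPS1]. Counting jets along leaves comes from the algebraicity criteria of Bost and of Bogomolov–McQuillan [Bos, BM]. The use of Bott vanishing follows [Po, GP]. The use of Hodge symmetry and of idempotents to split tangent bundles follows [LPT, DPPT1, DPPT2].

A vector bundle is *numerically flat* if it and its dual are nef. On a compact Kähler manifold, such bundles form an abelian category closed under extensions and tensor products. Its simple objects are the irreducible unitary flat bundles [DPS2].

## 2. Leaves with trivial canonical bundle

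**Proposition 2.1.** *Let $F$ be a regular foliation of rank $p\ge1$ with $c_1(F)=0$ on a compact Kähler manifold $(X,\omega)$. Let $S$ be a leaf. Then $\omega^p|_S$ is not the differential of a bounded smooth form on $S$.*

*Proof.* A finite foliated atlas of $X$ shows that $(S,\omega)$ is complete and has bounded geometry of all orders. By the $\partial\bar\partial$-lemma, $\det F$ has a flat Hermitian metric. Hence $\operatorname{Ric}(\omega|_S)=i\partial\bar\partial f$, where $f$ is the restriction of a smooth function on $X$. From now on we work on $S$.

Fix $\varepsilon>0$. By Cheng and Yau [CY, Theorem 4.4], on a complete Kähler manifold of bounded geometry the equation
$$\omega_\varepsilon^p=e^{\varepsilon u+f}\omega^p,\qquad \omega_\varepsilon=\omega+i\partial\bar\partial u,$$
has a solution $u$ that is bounded with bounded derivatives, and $\omega_\varepsilon$ is uniformly equivalent to $\omega$. These bounds depend on $\varepsilon$. However, the Omori–Yau maximum principle gives $\varepsilon u\le\|f\|_\infty$. Moreover
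$$\operatorname{Ric}(\omega_\varepsilon)=\varepsilon(\omega-\omega_\varepsilon)\ge-\varepsilon\omega_\varepsilon .$$

Let $\varrho$ be the $\omega_\varepsilon$-distance from a fixed point, and put $\chi=e^{-2p\sqrt\varepsilon\,\varrho}$. By Bishop's volume comparison, $\chi$ is integrable. It is Lipschitz, and almost everywhere
$$i\partial\chi\wedge\bar\partial\chi\le4p^2\varepsilon\,\chi^2\omega_\varepsilon. \tag{2.1}$$
Since $S$ is complete and $\chi$ and $d\chi$ are integrable, the integrations by parts below are valid. Set
$$J_j=\int_S\chi e^{-\varepsilon u}\,\omega^j\wedge\omega_\varepsilon^{p-j}.$$
For $j<p$, the form $\Theta=\omega^j\wedge\omega_\varepsilon^{p-j-1}$ is closed and positive. Integration by parts, the Cauchy–Schwarz inequality and (2.1) give
$$\begin{aligned}
J_{j+1}-J_j&=-\int_S\chi e^{-\varepsilon u}\,i\partial\bar\partial u\wedge\Theta\\
&=\operatorname{Re}\int_S e^{-\varepsilon u}\bigl(i\partial\chi\wedge\bar\partial u-\varepsilon\chi\, i\partial u\wedge\bar\partial u\bigr)\wedge\Theta\\
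&\le\int_S\frac{e^{-\varepsilon u}}{4\varepsilon\chi}\,i\partial\chi\wedge\bar\partial\chi\wedge\Theta\ \le\ p^2J_j .
\end{aligned}$$
Since $J_0=\int\chi e^f\omega^p$, it follows that
$$\int_S\chi\,\omega_\varepsilon\wedge\omega^{p-1}\le e^{2\|f\|_\infty}(1+p^2)^{p-1}\int_S\chi\,\omega^p .$$
Applying (2.1) again, we find a constant $C$ independent of $\varepsilon$ with
$$\int_S\chi^{-1}|d\chi|^2_\omega\,\omega^p\le C^2\varepsilon\int_S\chi\,\omega^p,
\qquad\text{hence}\qquad
\int_S|d\chi|_\omega\,\omega^p\le C\sqrt\varepsilon\int_S\chi\,\omega^p .$$

Suppose that $\omega^p=d\eta$ with $\eta$ bounded. Then
$$\int_S\chi\,\omega^p=-\int_S d\chi\wedge\eta\le C'\sqrt\varepsilon\int_S\chi\,\omega^p,$$
with $C'$ independent of $\varepsilon$. This is absurd for small $\varepsilon$. ∎

**Proof of Theorem D(1).** By [DPPT2, §3.4], the conclusion holds provided that the image of $[\omega^p]$ under $H^p(X,\Omega^p_X)\to H^p(X,\det F^*)$ is nonzero. If this image vanished, a $\bar\partial$-primitive on $X$ would restrict on each leaf to a bounded $(p,p-1)$-form $\eta$ with $d\eta=\omega^p$. Proposition 2.1 excludes this. ∎

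## 3. Proof of Theorem B

Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$, and let $\pi$ be a Poisson structure of minimal rank $2r$.

**Lemma 3.1.** *If $r>0$, there is a holomorphic $2$-form $\sigma$ with $\langle\pi,\sigma\rangle\ne0$.*

*Proof.* On a Kähler manifold of dimension $m\geq 2$, a $(2,0)$-vector $\beta$ and a $(2,0)$-form $\tau$ satisfy
$$\tau\wedge\iota_\beta(\omega^2)\wedge\omega^{m-2}=c_m\langle\beta,\tau\rangle\,\omega^m,\qquad c_m\ne0, \tag{3.1}$$
as one checks in a unitary frame.

Choose a minimal nonempty closed analytic subset $Y\subset D_{2r}(\pi)$ invariant under local Hamiltonian flows. Its components and its singular locus are invariant, so $Y$ is a compact manifold. The symplectic leaves form a regular foliation of rank $2r$ on $Y$, whose determinant is trivialized by $\pi^r$. Let $S$ be a leaf and $\sigma_S$ its symplectic form. This form is bounded because $Y$ is compact.

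The $(0,2)$-form $\iota_\pi\omega^2$ on $X$ is $\bar\partial$-closed. Suppose it equals $\bar\partial\xi$. Then (3.1) on $S$ shows that $\omega^{2r}|_S$ is a constant multiple of $d(\sigma_S\wedge\xi\wedge\omega^{2r-2})$, contrary to Proposition 2.1.

So $\iota_\pi\omega^2$ is $\bar\partial$-cohomologous to $\bar\sigma$ for a nonzero holomorphic $2$-form $\sigma$. Applying (3.1) on $X$ gives
$$0\ne\int_X\sigma\wedge\bar\sigma\wedge\omega^{n-2}=c_n\int_X\langle\pi,\sigma\rangle\,\omega^n .\qquad∎$$

**Proposition 3.2.** *There are regular foliations $F,G$ with $T_X=F\oplus G$ and $\operatorname{rk}F=2r$, and a holomorphic $2$-form $\sigma$ with kernel $G$. In local product coordinates for $F$ and $G$, the structure $\pi$ is the product of a symplectic structure along $F$ and a Poisson structure along $G$.*

Since $\sigma^j\neq 0$ for $j\le r$, this proves Theorem B.

*Proof.* For a holomorphic $2$-form $\sigma$, the endomorphism $\theta=\pi^\sharp\sigma^\flat$ of $T_X$ has constant characteristic polynomial. Choose $\sigma$ to maximize the number of nonzero eigenvalues, counted with multiplicity. Write $T_X=F\oplus G$, with $\theta$ invertible on $F$ and nilpotent on $G$.

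Choose a polynomial $P$ with $P(\theta)=\theta^{-1}$ on $F$ and $P(\theta)=0$ on $G$. The map $\sigma^\flat P(\theta)$ is skew, and we replace $\sigma^\flat$ by it. Now $\theta$ is the projection onto $F$, and $\ker\sigma=G$. Consequently $\pi=\pi_F+\pi_G$, where $\pi_F\in\Lambda^2F$ is inverse to $\sigma|_F$ and $\pi_G\in\Lambda^2G$.

The form $\sigma$ is closed because $X$ is compact Kähler. So $G$ is involutive, and $\sigma$ is locally pulled back from a symplectic form on the leaf space of $G$. Hence the local first integrals of $G$ are closed under the Poisson bracket. Their Hamiltonian fields span $F$, so $F$ is involutive. These fields preserve $\pi$ and $\pi_F$, and therefore also $\pi_G$. This gives the local product description. In particular, $\pi_G$ is a Poisson structure of minimal rank $2r-\operatorname{rk}F$.

Suppose that $\operatorname{rk}F<2r$. Lemma 3.1 gives a holomorphic $2$-form $\tau$ with $\langle\pi_G,\tau\rangle\ne0$, and we may replace $\tau$ by its component in $\Lambda^2G^*$. Then $\pi^\sharp(\sigma+\tau)^\flat$ is the identity on $F$ and has nonzero trace on $G$. This contradicts the choice of $\sigma$. ∎

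## 4. A flatness theorem

In this section $W$ is a normal projective variety, $W^\circ\subset W$ is a smooth open set with finite complement, and $F$ is a regular algebraic foliation of rank $p\ge1$ on $W^\circ$. An *$F$-curve* is an irreducible algebraic curve in $W$ that is tangent to $F$ at its general point. We say that $F$ is *transcendental* if the $F$-curves lie in a countable union of proper subvarieties.

**Theorem 4.1.** *Suppose that $F$ is transcendental and that $\det F$ has degree zero on every complete curve in $W^\circ$. Let $H$ be a sufficiently high power of an ample line bundle. Let $\Sigma$ be a very general member of $|H|$; if $W=W^\circ$, we also allow $\Sigma=W$. Then $F|_\Sigma$ is numerically flat.*

**Lemma 4.2.** *Let $x\in W^\circ$ lie on no $F$-curve, and let $N$ be a positive integer. For infinitely many $m$, the sections of $H^m$ generate all jets of order $Nm$ at $x$ along the leaf.*

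*Proof.* Let $I\subset\widehat{\mathcal O}_{W,x}$ be the ideal of the germ of the leaf. Let $\mathfrak a_j$ be the $\mathfrak m_x$-primary ideal sheaf with completion $I+\widehat{\mathfrak m}_x^{\,j}$. For an irreducible curve $C$, put
$$\mu_j(C)=\frac1j\sum_\beta\operatorname{ord}_\beta\mathfrak a_j=\sum_\beta\min\Bigl(\frac{\operatorname{ord}_\beta I}{j},\ \operatorname{ord}_\beta\mathfrak m_x\Bigr),$$
where $\beta$ runs over the branches of $C$ at $x$. This number is nonincreasing in $j$. Put $K=2N+2$.

*Claim.* For each closed $Y\subset W$ there is a $j$ such that $H\cdot C\ge K\mu_j(C)$ for all irreducible curves $C\subset Y$.

We argue by induction on $e=\dim Y$. We may assume that $Y$ is irreducible, contains $x$, and has $e\ge1$.

The ring $\widehat{\mathcal O}_{Y,x}/I$ has dimension less than $e$. Otherwise an $e$-dimensional formal branch of $Y$ would lie in the leaf. Cutting $Y$ by $e-1$ members of a system of parameters would then give an algebraic curve with a branch in the leaf, that is, an $F$-curve through $x$.

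Thus $\mathcal O_Y/\mathfrak a_j$ has length $O(j^{e-1})$. For large $m$ there is therefore a nonzero section $s\in H^0(Y,H^m)$ lying in $\mathfrak a_{Km}$. If $s|_C\ne0$, then
$$mH\cdot C\ge\sum_\beta\operatorname{ord}_\beta s\ge Km\,\mu_{Km}(C).$$
The curves in the zero set of $s$ are covered by induction. This proves the claim.

Apply the claim to $Y=W$, and blow up $\mathfrak a_j$, with exceptional Cartier divisor $D$. The claim says that $jH-KD$ is nef. Since $tH-D$ is ample for $t\gg0$, the divisor $2jH-KD$ is ample. Serre vanishing gives
$$H^1(W,H^{2jl}\otimes\mathfrak a_j^{Kl})=0\qquad(l\gg0).$$
As $\mathfrak a_j^{Kl}\subset\mathfrak a_{jKl}$, the lemma holds with $m=2jl$. ∎

**Proof of Theorem 4.1.** Put $n=\dim\Sigma$, $\delta=H^n\cdot\Sigma$ and $E=F^*|_\Sigma$. Let $\rho_{i,M}$ be the rank of the subsheaf of $\operatorname{Sym}^iE\otimes H^M$ generated by global sections.

*Step 1: semistability.* The bundle $F$ is $H$-semistable. Otherwise its maximal destabilizing subsheaf $F_1$ has positive slope. The map $\Lambda^2F_1\to F/F_1$ induced by the bracket vanishes for slope reasons, so $F_1$ is involutive. By the restriction theorem [Fl], $F_1$ is ample on a general complete intersection curve of high degree. The leaves of $F_1$ through such curves are algebraic [BM; KST, Theorem 1], contrary to transcendence.

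By [Fl] again, there are smooth successive hyperplane sections $\Sigma=\Sigma_n\supset\dots\supset\Sigma_1$ such that $E|_{\Sigma_1}$ is semistable of degree zero. All its symmetric powers are then semistable too.

*Step 2: an upper bound.* Put $P_1(M)=\delta M+1$ and $P_k(M)=\sum_{l=0}^MP_{k-1}(l)$. Let $\mathcal G$ be a subsheaf of rank $\rho$ of $(\operatorname{Sym}^iE\otimes H^M)|_{\Sigma_k}$. We claim that $h^0(\mathcal G)\le\rho P_k(M)$ for $M\ge0$, and that $h^0(\mathcal G)=0$ for $M<0$.

For $k=1$ this follows from semistability, since no nonzero section vanishes at $\delta M+1$ points. For $k>1$, replace $\mathcal G$ by its saturation. Its restriction to $\Sigma_{k-1}$ is then a subsheaf of rank $\rho$, and
$$h^0(\mathcal G)\le\sum_{l\ge0}h^0\bigl((\mathcal G\otimes H^{-l})|_{\Sigma_{k-1}}\bigr).$$
The claim follows by induction. In particular,
$$h^0(\Sigma,\operatorname{Sym}^iE\otimes H^M)\le\rho_{i,M}P_n(M),\qquad P_n(M)\sim\delta M^n/n!. \tag{4.1}$$

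*Step 3: a lower bound.* Choose $x\in\Sigma$ lying on no $F$-curve. Fix positive integers $h$ and $N$, and let $m\to\infty$ through the values given by Lemma 4.2.

Let $\mathcal J$ be the restriction to $\Sigma$ of the bundle of leafwise $Nm$-jets of sections of $H^m$. It has a filtration with quotients $\operatorname{Sym}^iE\otimes H^m$ for $0\le i\le Nm$. Its rank is
$$R_m=\#\{b\in\mathbb N^p:|b|\le Nm\}.$$
Global sections generate $\mathcal J$ at $x$, so $\mathcal O_\Sigma^{R_m}$ injects into $\mathcal J$. Twisting by $H^{hm}$ gives
$$R_m\,h^0(\Sigma,H^{hm})\le\sum_{i\le Nm}h^0(\Sigma,\operatorname{Sym}^iE\otimes H^{(h+1)m}).$$
Together with (4.1), this yields
$$\liminf_m\frac1{R_m}\sum_{i\le Nm}\rho_{i,(h+1)m}\ \ge\ \Bigl(\frac h{h+1}\Bigr)^n. \tag{4.2}$$

*Step 4: restriction to curves.* Outside a countable union $\mathcal Z$ of proper subvarieties of $\Sigma$, the global sections of each $\operatorname{Sym}^iE\otimes H^M$ span a space of dimension $\rho_{i,M}$. Let $g:C\to\Sigma$ be the normalization of a curve not contained in $\mathcal Z$, and put $\delta'=\deg g^*H$.

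Suppose that $g^*E$ is not nef. Let $\mu=(\mu_1,\dots,\mu_p)$ be its Harder–Narasimhan slopes, repeated according to rank. At least one of them is negative. In characteristic zero, the slopes of $g^*(\operatorname{Sym}^iE\otimes H^M)$ are the numbers $b\cdot\mu+M\delta'$ with $|b|=i$. Global sections lie in the part of nonnegative slope, so
$$\rho_{i,M}\le\#\{b\in\mathbb N^p:|b|=i,\ b\cdot\mu\ge-M\delta'\}.$$

The left side of (4.2) is therefore at most the proportion, by volume, of the simplex $\{b\in\mathbb R^p_{\ge0}:|b|\le1\}$ on which $b\cdot\mu\ge-(h+1)\delta'/N$. Let $N\to\infty$, and then let $h\to\infty$. We find that $b\cdot\mu\ge0$ almost everywhere on the simplex, which is false.

So $E$ is nef on every curve not contained in $\mathcal Z$; that is, $E$ is *almost nef*. By Höring and Peternell [HP, Theorem 1.8], an almost nef bundle with numerically trivial determinant on a projective manifold is numerically flat. ∎

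## 5. Proofs of Theorems D(2) and C

We use two known results about a regular foliation $F$ with $c_1(F)=0$ on a projective manifold $X$.

- **(Druel** [Dr1, §6; Dr2, §8], building on [LPT].**)** There is a finite étale cover $X_0\times Y_0\to X$ on which $F=T_{X_0}\boxplus\mathcal H_0$, where no positive-dimensional subvariety through a very general point of $Y_0$ is tangent to $\mathcal H_0$.
- **(Druel–Pereira–Pym–Touzet** [DPPT2, Theorem 1.1].**)** If $F$ is numerically flat, then it is Hermitian flat.

**Proof of Theorem D(2).** Take Druel's cover. Restricting to the factors shows that $c_1(X_0)=0$ and that $\mathcal H_0$ is regular with $c_1(\mathcal H_0)=0$. By Theorem 4.1, $\mathcal H_0$ is numerically flat, hence Hermitian flat. By the Beauville–Bogomolov theorem, $X_0$ has a finite étale cover $M\times A$, with $M$ simply connected and $A$ abelian. Put $Y=A\times Y_0$ and $\mathcal H=T_A\boxplus\mathcal H_0$. ∎

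**Proof of Theorem C.** Take $T_X=F\oplus G$ from Proposition 3.2. The bundle $F$ is symplectic, so $c_1(F)=0$. By Theorem D(2), we may assume that $X=M\times Y$ and $F=T_M\boxplus\mathcal H$.

Since $M$ is compact and $H^0(M,T_M)=0$, the projection $T_X\to F$ along $G$ has the form $\mathrm{id}\boxplus\phi$, for a retraction $\phi:T_Y\to\mathcal H$. Thus $G$ is the pullback of $\ker\phi$. The holomorphic $1$-form $\phi$ has unitary flat coefficients, so it is closed.

On the universal cover $\widetilde Y$, choose a parallel frame $v_1,\dots,v_a$ of $\mathcal H$ and write $\phi=\sum dz_i\otimes v_i$. The fields $v_i$ are bounded, hence complete. Their brackets lie in $\mathcal H$ and are killed by every $dz_l$, so they vanish. Thus the $v_i$ generate an action of $\mathbb C^a$ for which $z:\widetilde Y\to\mathbb C^a$ is equivariant.

It follows that $\widetilde Y\cong\mathbb C^a\times Z$, where $Z=z^{-1}(0)$. On $\widetilde X=(M\times\mathbb C^a)\times Z$, the foliations $F$ and $G$ are tangent to the two factors. By Proposition 3.2 this is a Poisson product with symplectic first factor. That factor has dimension $2r$, so the Poisson structure of $Z$ has a zero. ∎

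## 6. Proof of Theorem A

Let $L$ be the given ample line bundle. We suppose that $D_0(\pi)$ is finite or empty, and derive a contradiction.

### 6.1. A minimal invariant subvariety

For a local generator $s$ of $L$, define a vector field $Z_s$ by $\{f,s\}=Z_s(f)s$. The axioms give
$$Z_{gs}=Z_s+g^{-1}\{\,\cdot\,,g\},\qquad \mathcal L_{Z_s}\pi=-c\pi. \tag{6.1}$$
So the $Z_s$ and the Hamiltonian fields generate a coherent involutive sheaf $\mathcal A$ of vector fields. Their local flows preserve $\mathcal A$ and the rank of $\pi$. Call a Zariski closed set *invariant* if these flows preserve it. Irreducible components and singular loci of invariant sets are invariant.

Choose an invariant subvariety $W$ of minimal positive dimension $d$. Let $W^\circ$ be the set of smooth points of $W$ where both $\pi$ and the evaluation of $\mathcal A$ have maximal rank. Its complement $B$ is invariant, hence finite. Therefore each $Z_s$ vanishes at the points of $B$.

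The flows lift to the normalization, so we may replace $W$ by its normalization. Then $L$ remains ample, $B$ remains finite, and the $Z_s$ still vanish on $B$.

On $W^\circ$ we have two regular foliations. One is the symplectic foliation $F$, of rank $2k\ge2$ and with trivial determinant. The other is the foliation $G\supset F$ spanned by $\mathcal A$. Minimality of $W$ gives:

**(M)** *A Zariski closed union of leaves of $G$ in $W^\circ$ is empty or all of $W^\circ$.*

Property (M) passes to connected finite étale covers of $W^\circ$.

### 6.2. Bott vanishing

Write $T$ for the tangent bundle of $W^\circ$. Let $a\in H^1(W^\circ,\Omega^1)$ be the Atiyah class of $L$, represented by the cocycle $d\log(s_j/s_i)$. For a bundle $U$ mapping to $T$, or to a restriction of $T$, write $a|_U$ for the induced class in $H^1(U^*)$. It vanishes exactly when $U\to T$ lifts to the Atiyah algebroid of $L$, that is, to first-order operators on $L$.

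**Lemma 6.1.** *Let $\Sigma$ be a smooth projective hypersurface in $W^\circ$, or in a finite étale cover of $W^\circ$. If $U\subset T|_\Sigma$ is a subbundle with $a|_U=0$, then $\operatorname{rk}U\le1$.*

*Proof.* The class $a\in H^1(\Sigma,\Omega^1|_\Sigma)$ comes from $H^1(\Sigma,U^\perp)$, where $U^\perp$ is the annihilator of $U$. If $\operatorname{rk}U\ge2$, then $\Lambda^{d-1}U^\perp=0$. Hence $c_1(L|_\Sigma)^{d-1}=0$, contrary to ampleness. ∎

Such hypersurfaces exist because $B$ is finite. Hence $a|_F\ne0$ on each of them. By (6.1), the isomorphism $\pi^\sharp:F^*\to F$ carries $a|_F$, up to sign, to the class $\kappa$ of the cocycle $Z_{s_j}-Z_{s_i}$.

If $G=F$, this cocycle would be a coboundary. So $G$ has rank $2k+1$, we have $d\ge3$, and there is an exact sequence
$$0\to F\to G\xrightarrow{\ \alpha\ }\mathcal O_{W^\circ}\to0,\qquad\alpha(Z_s)=1. \tag{6.2}$$
Its class is $\kappa$, so it does not split on any such $\Sigma$.

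### 6.3. The symplectic foliation is transcendental

**Lemma 6.2.** *Let $Z$ be a rational vector field on $W$ that is regular at a point $b$ and vanishes there. Extend $Z$ to a derivation of a finite extension $K'$ of $\mathbb C(W)$. Then $K'$ has a valuation $\nu$, trivial on $\mathbb C$ and with residue field $\mathbb C$, such that $\nu(Zg)\ge\nu(g)$ for all $g\in K'$.*

*Proof.* Choose an injective local homomorphism $\gamma:\mathcal O_{W,b}\to\mathbb C[[u]]$. For instance, take a point over $b$ on a resolution, and send local coordinates there to algebraically independent series without constant term. The map
$$\Phi(g)=\sum_{l\ge0}\gamma(Z^lg)\,t^l/l!$$
is an injective ring homomorphism with $\Phi\circ Z=\partial_t\circ\Phi$. Since $Z$ acts on the finite-dimensional spaces $\mathcal O_{W,b}/\mathfrak m_b^{j+1}$, the coefficient of $u^j$ in $\Phi(g)$ is a finite linear combination of functions $t^le^{\lambda t}$.

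Order the divisible group $\Gamma=\mathbb Q\times\mathbb C\times\mathbb Q$ lexicographically, identifying $\mathbb C$ with $\mathbb R^2$. Write the monomial with exponent $(j,\lambda,l)$ as $u^je^{\lambda t}t^{-l}$. The Hahn series field $\mathbb C((\Gamma))$ is algebraically closed and contains the image of $\Phi$. Let $\nu$ be its standard valuation. The termwise rule
$$\partial_t(u^je^{\lambda t}t^{-l})=(\lambda-lt^{-1})\,u^je^{\lambda t}t^{-l}$$
defines a derivation with $\nu(\partial_tg)\ge\nu(g)$.

Extend $\Phi$ to an embedding of $K'$ in $\mathbb C((\Gamma))$. It still intertwines $Z$ and $\partial_t$, because derivations extend uniquely to algebraic extensions. Now restrict $\nu$ to $K'$. ∎

**Proposition 6.3.** *The foliation $F$ is transcendental.*

*Proof.* Suppose not. The curves on $W$ form countably many families. So there are a smooth variety $Y$, a smooth projective family $\mathcal C\to Y$ of connected curves, and a dominant morphism $e:\mathcal C\to W$ that maps each fibre $C_y$ onto an $F$-curve.

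A vector $\tau\in T_yY$ defines a section $\delta_\tau$ of $e^*(T/F)$ on the connected curve $C_y\cap e^{-1}(W^\circ)$. This section is flat for the Bott connection, because local first integrals of $F$ are constant along the fibres. By (6.1), the $Z_s$ define a global flat section $\bar Z$ of $T/F$. Hence:

$(*)$ *If $\delta_\tau=e^*\bar Z$ at one point of $C_y\cap e^{-1}(W^\circ)$, then this holds at all of its points.*

*Case 1: $B$ is empty.* Since $e$ is a submersion somewhere, $(*)$ gives $y$ and $\tau$ with $\delta_\tau=e^*\bar Z$ on $C=C_y$. Let $\mathcal T\subset T_{\mathcal C}|_C$ be the preimage of $\mathbb C\tau$. The differential of $e$ maps the extension
$$0\to T_C\to\mathcal T\to\mathcal O_C\to0$$
to the pullback of (6.2), inducing the identity on $\mathcal O_C$. So $e^*\kappa$ comes from $H^1(C,T_C)$.

The composite $T_C\to e^*F\cong e^*F^*\to\Omega^1_C$ vanishes by skew-symmetry. But $e^*\kappa$ maps to $\pm c_1(e^*L)\ne0$ in $H^1(C,\Omega^1_C)$. This is a contradiction.

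*Case 2: there is a point $b\in B$.* Let $s$ generate $L$ at $b$, and put $Z=Z_s$. Choose a hyperplane section $\Sigma\subset W^\circ$. Every curve $e(C_y)$ meets $\Sigma$. So there is a subvariety
$$\mathcal D\subset\mathcal C\times_Ye^{-1}(\Sigma)$$
whose first evaluation map $q_1:\mathcal D\to W$ is dominant and generically finite. Let $q_2:\mathcal D\to\Sigma$ be the second evaluation map.

Lift $Z$ through $q_1$ to a rational vector field on $\mathcal D$. By $(*)$, at a general point the vector $dq_2(Z)$ lies in $G$ and satisfies $\alpha(dq_2(Z))=1$.

Take the valuation $\nu$ of $\mathbb C(\mathcal D)$ given by Lemma 6.2. Since $\Sigma$ is projective, $\nu$ has a centre on $\Sigma$ via $q_2$. This centre is a closed point $x$ of $W^\circ$. Choose regular parameters $x_1,\dots,x_d$ of $W$ at $x$, and extend $\alpha$ to a regular $1$-form $\sum h_i\,dx_i$ near $x$. Then
$$1=\sum_i q_2^*(h_i)\,Z(q_2^*x_i).$$
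Here $\nu(q_2^*h_i)\ge0$ and $\nu(Z(q_2^*x_i))\ge\nu(q_2^*x_i)>0$. So the right side has positive valuation, a contradiction. ∎

### 6.4. Flat bundles on $W^\circ$

Let $H$ be a sufficiently high power of $L$, and fix a very general $\Sigma\in|H|$. It has dimension $d-1\ge2$. By Theorem 4.1 and (6.2), both $F|_\Sigma$ and $G|_\Sigma$ are numerically flat.

**Lemma 6.4.** *Let $\mathcal E$ be an algebraic vector bundle on $W^\circ$ with $\mathcal E|_\Sigma$ numerically flat. Restriction to $\Sigma$ is bijective on $H^0(\mathcal E)$ and injective on $H^1(\mathcal E)$. In particular, restriction is fully faithful on such bundles.*

*Proof.* It suffices to show that $H^i(W^\circ,\mathcal E\otimes H^{-1})=0$ for $i\le1$.

Embed $W$ in $\mathbb P^N$ by $H$, and choose a coherent extension $\overline{\mathcal E}$ of $\mathcal E$. For $i<d$, the sheaf $\mathcal Ext^{N-i}(\overline{\mathcal E},K_{\mathbb P^N})$ is supported on $B$. Serre duality and local duality therefore show that
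$$H^i_B(\overline{\mathcal E}\otimes H^{-l})\to H^i(W,\overline{\mathcal E}\otimes H^{-l})$$
is bijective for $i<d$ and $l\gg0$. As $d\ge3$, we get $H^i(W^\circ,\mathcal E\otimes H^{-l})=0$ for $i\le1$ and $l\gg0$.

Kodaira vanishing with unitary flat coefficients gives $H^i(\Sigma,\mathcal E\otimes H^{-l})=0$ for $i\le1$ and all $l\ge1$. Descending induction on $l$ finishes the proof. ∎

The Lefschetz theorem for quasi-projective manifolds gives $\pi_1(\Sigma)\cong\pi_1(W^\circ)$ [GM]. So each local system on $\Sigma$ extends uniquely to $W^\circ$. By [De], the extension defines an algebraic bundle with flat connection, exactly and functorially.

**Lemma 6.5.** *Let $U$ be a unitary flat bundle on $\Sigma$, extended to $W^\circ$ in this way.*

1. *Every holomorphic $U$-valued $1$-form $\gamma_0$ on $\Sigma$ is the pullback of a closed holomorphic $U$-valued $1$-form $\gamma$ on $W^\circ$.*
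2. *Suppose that $U$ is irreducible, that $U\subset G|_\Sigma$, and that $a|_U\ne0$ on $\Sigma$. Then there is a retraction $T|_\Sigma\to U$.*

*Proof.* (1) The form $\gamma_0$ is closed. So $\nabla(w,g)=(\nabla w+g\gamma_0,dg)$ is a flat connection on $U\oplus\mathcal O_\Sigma$. It extends to a flat extension of $\mathcal O$ by $U$ on $W^\circ$. By Lemma 6.4, the section $(0,1)$ extends to a section lifting $1$. Let $\gamma$ be its covariant derivative.

(2) By Lemma 6.4, the inclusion extends to a map $j:U\to G$ on $W^\circ$. By Hodge symmetry, $a|_U$ is represented on $\Sigma$ by the conjugate $\bar\gamma_0$ of a nonzero holomorphic $U$-valued $1$-form. Extend $\gamma_0$ to $\gamma$ by (1). The endomorphism $\gamma\circ j$ of $U$ is a scalar $\lambda$, and it suffices to show that $\lambda\ne0$.

Let $s_\Sigma$ be a section of $H$ defining $\Sigma$. Choose a smooth Hermitian metric on $H|_{W^\circ}$ with $|s_\Sigma|=1$ near $B$. Its Chern form $\omega$ has compact support in $W^\circ$. Contraction with $j$ gives a $\bar\partial$-closed $U^*$-valued $(0,1)$-form $\iota_j\omega$, which represents a nonzero multiple of $a|_U$. Contracting the identity $\gamma\wedge\omega^d=0$ with $j$ gives
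$$\lambda\operatorname{rk}(U)\,\omega^d=d\cdot\langle\gamma\wedge\iota_j\omega\rangle\wedge\omega^{d-1},$$
where $d=\dim W$.

Now integrate over $W^\circ$. The function $\log|s_\Sigma|$ has compact support, and $\langle\gamma\wedge\iota_j\omega\rangle\wedge\omega^{d-2}$ is $\bar\partial$-closed. By the Poincaré–Lelong formula, the integral of the right side is a nonzero multiple of
$$\int_\Sigma\langle\gamma_0\wedge\bar\gamma_0\rangle\wedge\omega^{d-2}.$$
This is nonzero because $\omega|_\Sigma$ represents a Kähler class. ∎

**Lemma 6.6.** *There is a unitary flat line bundle $\ell$ on $W^\circ$ with a nonzero map $\ell\to F$ that lifts to the Atiyah algebroid of $L$.*

*Proof.* We work in the category of numerically flat bundles on $\Sigma$. Let $U\subset G|_\Sigma$ be maximal among semisimple subobjects that admit a retraction $\phi:T|_\Sigma\to U$. Since (6.2) does not split on $\Sigma$, we have $U\ne G|_\Sigma$. Choose a simple subobject $\ell$ of $G|_\Sigma\cap\ker\phi$.

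Suppose that $a|_\ell\ne0$. Lemma 6.5 gives a retraction $\gamma$ onto $\ell$. The map $(\phi,\gamma):T|_\Sigma\to U\oplus\ell$ is then invertible on $U\oplus\ell$, contrary to the maximality of $U$.

So $a|_\ell=0$, and $\ell$ has rank one by Lemma 6.1. Also $\ell\subset F|_\Sigma$, since otherwise $\ell$ would split (6.2). By Lemma 6.4, the map $\ell\to F$ extends to $W^\circ$, and $a|_\ell$ vanishes there. ∎

### 6.5. End of the proof

Let $v$ be the lift of $\ell\to F$ given by Lemma 6.6. For a local section $e$ of $\ell$, the operator $v(e)$ acts on functions and on all powers of $L$. We show that the general integral curve of $\ell$ is algebraic. This contradicts Proposition 6.3.

**Case 1: $\ell$ is torsion.** Replace $W^\circ$ by a connected finite étale cover trivializing $\ell$. Replace $W$ by its normalization in that cover, and $\Sigma$ by its preimage.

Now $v$ is a vector field tangent to $F$, together with a lift to $L$. Since $W$ is normal and $B$ is finite, $v$ acts as a derivation of degree zero on $\bigoplus_mH^0(W,L^m)$. It thus generates a one-parameter subgroup of the linear algebraic group $\operatorname{Aut}(W,L)$. Let $\mathbb T$ be the Zariski closure of this subgroup, and let $\mathfrak t$ be the space of vector fields induced by the Lie algebra of $\mathbb T$.

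The flow of $v$ preserves the foliation $G$, so $\mathbb T$ does too. For $\xi\in\mathfrak t$, the section of $T/G$ defined by $\xi$ is therefore flat for the Bott connection. By (M), $\xi$ is either nowhere tangent to $G$ or everywhere tangent to $G$.

Suppose that $\xi\neq0$ is everywhere tangent to $G$. Then $\xi|_\Sigma\ne0$, because $H^0(\Sigma,G\otimes H^{-l})=0$ for all $l\ge1$. A nonzero section of a numerically flat bundle has no zeros.

So in either case a nonzero $\xi\in\mathfrak t$ has no zeros on $\Sigma$. Thus $\mathfrak t\otimes\mathcal O_\Sigma$ is a subbundle of $T|_\Sigma$. It lifts to the Atiyah algebroid of $L$, so Lemma 6.1 gives $\mathfrak t=\mathbb Cv$. The general integral curve of $v$ is then an orbit of $\mathbb T$, hence algebraic.

**Case 2: $\ell$ is not torsion.** By Lemma 6.4, no nonzero power of $\ell$ has a nonzero section on $W^\circ$. Taking norms shows that the same holds on every normal finite cover of $W^\circ$.

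Let $A$ be the Albanese variety of $\Sigma$. By Lemma 6.5(1) and the isomorphism of fundamental groups, the Albanese map extends to a holomorphic map $\psi:W^\circ\to A$. This map is algebraic, because meromorphic functions extend across $B$.

Up to a torsion line bundle, $\ell|_\Sigma$ is the pullback of some $\tau\in\operatorname{Pic}^0(A)$. By Lemma 6.4 the same holds on $W^\circ$. After a finite étale cover, we may therefore assume that $\ell=\psi^*\tau$. Since $H^0(\ell^{-1})=0$, the image of $\ell$ in $T$ is tangent to the fibres of $\psi$. If the general fibre is a curve, we are done. So suppose it has dimension at least two.

Let $K_0\subset K=\mathbb C(W)$ be the function field of the image of $\psi$, and let $Y$ be the generic fibre. Then $Y$ is the complement of a finite set in a projective $K_0$-variety of dimension at least two. Hence $V=H^0(Y,H)$ is finite-dimensional over $K_0$. For a local generator $e$ of $\tau$ near a point of $\psi(W^\circ)$, the operator $D=v(e)$ acts $K_0$-linearly on $V$.

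*We claim that $D$ is nilpotent.* Let $\lambda$ be an eigenvalue; it is algebraic over $K_0$. Over some finite extension $K'$ of $K$, there is a nonzero rational section $s$ of $H$ with $Ds=\lambda s$. Let $W'$ be the normalization of $W^\circ$ in $K'$. The rational section $\lambda e^{-1}$ of $\ell^{-1}$ on $W'$ does not depend on $e$. We show that it has no poles.

Let $\Delta'\subset W'$ be a prime divisor with image $\Delta\subset W^\circ$. Choose $e$ to generate $\tau$ at the image of the generic point of $\Delta$.

- If $\operatorname{ord}_\Delta$ is trivial on $K_0$, then $\lambda$ has no pole along $\Delta'$, since it is algebraic over $K_0$.
- Otherwise choose $g\in K_0^\times$ with $\operatorname{ord}_\Delta g\ne0$. The equation $Dg=0$ shows that the vector field underlying $D$ is tangent to $\Delta$. It therefore lifts to a logarithmic vector field along $\Delta'$. So $\lambda=Ds/s$ has no pole along $\Delta'$.

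Thus $\lambda e^{-1}\in H^0(W',\ell^{-1})=0$, which proves the claim.

In particular, a power of $D$ kills $H^0(W,H)$. Parametrize a general integral curve of $D$ by time, and trivialize $H$ along it by a $D$-parallel section. The homogeneous coordinates of the curve are then polynomials, so the curve is algebraic.

Both cases contradict Proposition 6.3. Hence $\dim D_0(\pi)\ge1$, and Theorem A is proved. ∎
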